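\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ins}{\mathsf{c}}
\newcommand{\vir}{\mathrm{vir}}
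\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Modularity of Noether--Lefschetz cycles in Chow groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14C25; Secondary 11F46, 14D07, 14N35}

\begin{abstract}
We prove that the Noether--Lefschetz cycles of any smooth projective family of surfaces are the Fourier coefficients of Siegel modular forms with values in the Chow groups of the base. The geometric genus is arbitrary, so the period domain need not be Hermitian.
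\end{abstract}

\maketitle

\section{The modularity theorem}

Throughout, schemes are defined over $\C$ and Chow groups have rational coefficients. Let $\pi\colon X\to S$ be a smooth projective family of connected surfaces of geometric genus $p_g$ over a smooth connected quasi-projective variety. Put $\cE=R^2\pi_*\cO_X$, and let $\Lambda$ be $R^2\pi_*\Z$ modulo torsion, with its unimodular intersection form. We fix a primitive constant local system $P\subset\Lambda$ of Hodge classes which contains the canonical class $K$ and an ample class $H$. Since $K$ is characteristic, $V=P^\perp$ is even. We denote its rank by $2k$, so that its signature is $(2p_g,2k-2p_g)$. The monodromy acts trivially on $V^\vee/V\cong P^\vee/P$.

For $T\in\Sym_r(\Q)$ and $\mu\in(V^\vee/V)^r$, let $\cZ(T,\mu)$ be the scheme of tuples $(s,\lambda_1,\dots,\lambda_r)$, where $s\in S$ and the $\lambda_i\in\mu_i+V_s$ are Hodge classes with $-\frac12(\lambda_i\cdot\lambda_j)=T$. It is finite and unramified over $S$, and it is empty unless $T\geq0$. Locally it is the zero scheme of the section $(\lambda_i^{0,2})_i$ of $\cE^{\oplus r}$. The resulting obstruction theory is algebraic, being given by the Gauss--Manin connection \cite{Bl}. Its virtual class is expressed through the Segre class of the normal cone by
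\begin{gather}\label{eq:vir}
[\cZ(T,\mu)]^\vir=\big\{c(\cE^{\oplus r})\cap s(\cZ(T,\mu),S)\big\}_{\dim S-rp_g}.
\end{gather}
The \emph{Noether--Lefschetz cycle} $Z(T,\mu)\in\CH^{rp_g}(S)$ is the direct image of this class. It is the usual cycle if $\cZ(T,\mu)$ has codimension $rp_g$, and $Z(0,0)=c_{p_g}(\cE)^r$. The construction is compatible with base change and with fiber products \cite{Man}.

For an even lattice $L$ we write $L^-$ for $L$ with the negated form. We write $\rho_L^{(r)}$ for the Weil representation of $\Mp_{2r}(\Z)$ on $\C[(L^\vee/L)^r]$, normalized so that the theta series of a positive definite $L$ has this type. The superscript is omitted if $r=1$.

\begin{theorem}\label{thm:main}
For every $r\geq1$ the generating series
\begin{gather*}
\Theta^{(r)}(\tau)=\sum_{T,\mu}Z(T,\mu)\,e^{2\pi i\tr(T\tau)}\,\fe_\mu
\end{gather*}
is a holomorphic Siegel modular form of genus $r$ and weight $k$. More precisely,
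\begin{gather*}
\Theta^{(r)}\in\operatorname{M}^{(r)}_k\big(\rho^{(r)}_{V^-}\big)\otimes_\Q\CH^{rp_g}(S).
\end{gather*}
\end{theorem}

In cohomology this is due to Kudla--Millson \cite{KM} and Garcia \cite{Ga}. For $p_g=1$ the period map takes values in an orthogonal Shimura variety, and the theorem follows from Kudla's modularity conjecture \cite{Ku1}, proved by Borcherds \cite{Bo2}, Zhang \cite{Zh}, and Bruinier--Raum \cite{BR,BRc}. Raum \cite{Ra} has since settled the conjecture for unitary groups of signature $(n,1)$. In these cases a single Hodge class defines a divisor, and the rational equivalences originate in the theory of divisors. When a single class imposes several conditions, modularity in Chow groups is a major open problem, see \cite[\S2.2]{GT} for signature $(a,b)$ and \cite{Ku2} for results that assume the Beilinson--Bloch conjecture. For $p_g>1$ even the first part of the next statement seems to be new.

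\begin{corollary}
The cycles $Z(T,\mu)$ span a finite dimensional subspace of $\CH^{rp_g}(S)$, of dimension at most $\dim\operatorname{M}^{(r)}_k(\rho^{(r)}_{V^-})$. If $V\neq0$, then $c_{p_g}(\pi_*\omega_{X/S})$ is a linear combination of the cycles $Z(m,\mu)$ with $m>0$.
\end{corollary}

The second part holds because a constant modular form of positive weight vanishes.

We mention two examples. For products of curves of genera $g$ and $g'$, the theorem says that the virtual cycles of homomorphisms between the two Jacobians form a modular form of weight $2gg'$ and level one with values in $\CH^{gg'}(\mathcal M_g\times\mathcal M_{g'})$. Next, let $\tilde C$ run through the \'etale cyclic triple covers of curves of genus $4$, and consider the surfaces $(\tilde C\times C_0)/(\Z/3\Z)$, where $C_0$ is the elliptic curve with $j=0$. If $P_\Q$ is spanned by the two fiber classes, then $V$ is a Hermitian lattice of signature $(3,3)$, and the $Z(m,\mu)$ are the pull-backs of Kudla's special cycles of codimension $3$. The period map to the nine-dimensional unitary Shimura variety is generically finite \cite{Fa}. So the series of these cycles is modular of weight $6$ in the Chow group of a dense open subset of that Shimura variety.

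Our rational equivalences come from torus localization on a Quot scheme of rank two subsheaves with fixed determinant. The idea of using this scheme, together with the recursion of \cite{EGL} in Chow groups, is taken from the recent proof of Bloch's conjecture for $p_g=0$ in \cite{OAI}. Localization on such schemes appears earlier in \cite{MOP,OP}. The fixed point contributions are of the kind studied by Mochizuki \cite{Mo} and by G\"ottsche, Nakajima, and Yoshioka \cite{GNY1,GNY2}, and their shape is predicted by the $u$-plane integral of \cite{MW}. We compute them in Section~\ref{sec:univ} by a blow-up argument in the spirit of \cite{FS,NY}. Inserting a power of the discriminant of the underlying elliptic curve then removes all curves of small degree, and only Noether--Lefschetz cycles remain. In this way weak Jacobi forms take the place of Borcherds products.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
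Since the space of modular forms is finite dimensional, it suffices to treat $\ell(\Theta^{(r)})$ for a linear form $\ell$ on the Chow group.

First let $r=1$ and put $\Theta=\Theta^{(1)}$. Corollary~\ref{cor:final} below provides weakly holomorphic modular forms $f$ of type $\rho_V$, the dual of $\rho_{V^-}$, with two properties. Their values at any given $\tau_0\in\H$ span $\C[V^\vee/V]$, and each formal series $\langle\ell(\Theta),f\rangle$ is a weakly holomorphic modular form whose weight exceeds that of $f$ by $k$. Choose such forms whose values at $\tau_0$ are a basis, and solve the linear system for $\ell(\Theta)$. We find that $\ell(\Theta)$ is the expansion at $\infty$ of a meromorphic modular form of weight $k$ and type $\rho_{V^-}$ that is holomorphic at $\tau_0$. As $\tau_0$ is arbitrary and $\Theta$ has no negative exponents, the assertion follows.

For $r\geq2$ we follow Zhang \cite{Zh}. By \eqref{eq:vir} we have $Z(T[u],\mu u)=Z(T,\mu)$ for $u\in\GL_r(\Z)$. Since $2k$ is congruent to the signature of $V^-$ modulo $4$, this is the symmetry condition of \cite{BR}. Consider the Fourier--Jacobi coefficient of index $m\in\Sym_{r-1}(\Q)$. Write each class $[\cZ(m,\mu')]^\vir$ as a combination of direct images of fundamental classes of smooth varieties $S'$, projective over $\cZ(m,\mu')$. Over $S'$ we have global Hodge classes $\lambda_2,\dots,\lambda_r$. Let $U\subset V$ be the primitive negative definite sublattice that they span over $\Q$, and let $V'=U^\perp\subset V$. The case $r=1$ applies over $S'$ to the primitive closure of $P\oplus U$ and gives a modular form $\Theta_{V'}$. The contribution of $S'$ to the Fourier--Jacobi coefficient is obtained from
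\begin{gather*}
\Theta_{V'}(\tau_1)\otimes\sum_{\lambda\in U^\vee}\exp\Big(-\pi i\lambda^2\tau_1-2\pi i\sum_{j\geq2}(\lambda\cdot\lambda_j)z_j\Big)\fe_\lambda
\end{gather*}
by pushing forward to $S$ and applying the natural intertwining map from $\rho_{(V'\oplus U)^-}$ to $\rho_{V^-}$. Hence the coefficient is a Jacobi form of weight $k$ and index $m$, and $\ell(\Theta^{(r)})$ is a symmetric formal Fourier--Jacobi series of cogenus $r-1$. The main theorem of \cite{BR}, with the correction \cite{BRc}, states that every such series, of any weight and any type with finite image, is a Siegel modular form.
\end{proof}

\begin{remark}
We do not treat singular fibers, and $V$ has to be the whole variable part of $H^2$. Therefore the theorem does not settle Kudla's conjecture in signature $(a,b)$ in general, nor the analogous conjecture on $\mathcal A_g$, which is known in cohomology by \cite{GGI}.
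\end{remark}

\section{Integrals over Hilbert schemes}

Let $a_1,a_2,t$ be variables of degree $1$ and $Q$ a variable of degree $2$. Put
\begin{gather*}
\delta=a_1-a_2,\qquad p_i=a_i^2-t^2,\qquad R=\Q[a_1,a_2,t,\delta^{-1}][[Q]].
\end{gather*}
\emph{Symmetric} means invariant under $a_1\leftrightarrow a_2$. We write $e^a$ for a trivial line bundle with equivariant first Chern class $a$, and $\Eu(We^a)=\sum_jc_j(W)a^{\rk W-j}$ for a class $W$ in $K$-theory.

In this section $\pi\colon Y\to B$ is any smooth projective family of surfaces over a smooth quasi-projective base, with relative Chern classes $-K$ and $c_2$, and $D_1,D_2$ are line bundles on $Y$, written additively. We denote the class of $R\mathcal{H}om_\pi$ by $\chi(\cdot,\cdot)$. Over $Y^{[n_1]}\times_BY^{[n_2]}$, with universal subschemes $Z_i$ and ideal sheaves $I_i$, put
\begin{gather*}
\cL_i=\cO(-D_i)e^{-a_i},\quad\cK_i=I_i\otimes\cL_i,\quad\cL=\cL_1\oplus\cL_2,\quad\cK=\cK_1\oplus\cK_2,\quad\cW=\cO e^{-t}\oplus\cO e^{t},\\
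\cV=\chi(\cL/\cK,\cW),\qquad\cN=\sum_{i\neq j}\big(\chi(\cL_i,\cL_j)-\chi(\cK_i,\cK_j)\big).
\end{gather*}
By Serre duality $\cV$ is a vector bundle. Both $\cV$ and $\cN$ have rank $2(n_1+n_2)$, and $\cN$ has weights $\pm\delta$. For $\gamma\in\CH^*(Y)$ let $\ins(\gamma)=\pi_*(\gamma\ch_2(\cK))$. For a class $\alpha$ defined for all $n_1,n_2$ we set
\begin{gather*}
\langle\alpha\rangle=\sum_{n_1,n_2\geq0}Q^{n_1+n_2}\operatorname{pr}_{B*}\Big(\alpha\,\frac{\Eu(\cV)}{\Eu(\cN)}\Big).
\end{gather*}
The next result is a relative version, in Chow groups, of the multiplicativity in \cite{EGL,GNY1}.

\begin{proposition}\label{prop:EGL}
There is a symmetric series $\cF(a_1,a_2,K,c_2,s)\in R[[K,c_2,s]]$, congruent to $s(a_1^2+a_2^2)/2$ modulo $Q$ and homogeneous of degree $2$ if $s$ is given degree $0$, such that
\begin{gather*}
\langle\exp\ins(\gamma)\rangle=\exp\pi_*\cF(a_1+D_1,a_2+D_2,K,c_2,\gamma)
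\end{gather*}
for all $Y/B$, all $D_i$, and every linear combination $\gamma$ of classes on $Y$ with formal coefficients.
\end{proposition}

\begin{proof}
We have $\ch_2(\cK)=\sum_i\big((a_i+D_i)^2/2-[Z_i]\big)$. The first terms account for $\cF$ modulo $Q$, and we omit them. The integrand then involves only classes supported on $Z_1\cup Z_2$, so it also makes sense for quasi-projective $Y$.

We apply the recursion of \cite[\S\S1--3]{EGL}. It pulls a class back from $Y^{[n]}$ to the nested Hilbert scheme $\PP(I_{n-1})$, which is generically finite of degree $n$ over $Y^{[n]}$, and pushes it forward to $Y^{[n-1]}\times_BY$. On $\PP(I_{n-1})$ the two ideal sheaves differ by the tautological line bundle, placed on the graph of the residual point. The direct images of the powers of its Chern class are polynomials in the Chern classes of $I_{n-1}$. These are identities in $K$-theory and in Chow groups. They hold relative to $B$ and equivariantly, and all direct images involved are proper. After $n=n_1+n_2$ steps we reach a class on $Y^n_B$ having the same direct image in the symmetric product as the integrand. It is a sum, over the partial diagonals, of direct images of universal expressions in $K,c_2,D_1,D_2,\gamma$ on the factors. Hence there is a universal series $\mathcal U$ in the classes $\kappa_M=\pi_*M$, where $M$ runs through the monomials in these five symbols, whose value is $\log\langle\exp\ins(\gamma)\rangle$. Its terms of given order in $Q$ and given total degree in the symbols are polynomials in the $\kappa_M$.

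To identify $\mathcal U$, let $Y$ be a disjoint union of $N$ copies of $\C^2$, with independent torus actions and with independent characters $D_i$ and constants $\gamma$ on the components. Define $\pi_*$ by localization. Then $\kappa_M$ is the sum of the values of $M/c_2$ on the components. The functions $M/c_2$ are linearly independent. So, as $N$ and the parameters vary, the values of any finite set of the $\kappa_M$ are Zariski dense. The left hand side is multiplicative under disjoint unions. Thus $\mathcal U$ is additive, hence linear in the $\kappa_M$, that is, $\mathcal U=\pi_*\cF$ for some series $\cF$. The case $N=1$ shows that $\cF$ depends on $a_i$ and $D_i$ only through $a_i+D_i$, and that it is symmetric and homogeneous.
\end{proof}

We define elements of $R$ by
\begin{gather*}
v=a_1+a_2,\qquad u=\partial_s\cF|_{K=c_2=s=0},\qquad u_i=\partial u/\partial a_i,\qquad\omega=u_1-u_2.
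\end{gather*}
Modulo $Q$ we have $u\equiv(a_1^2+a_2^2)/2$ and $\omega\equiv\delta$. We call an element of $R$ \emph{polynomial} if it lies in the polynomial ring $\Q[v,u,t,Q]$. For $\alpha\in\Q[v,u,t,Q^{\pm1}]$ and a section $o$ of $\pi$, let $\alpha_o$ be the class obtained by substituting $-c_1(\cK)|_o$ for $v$ and $\ch_2(\cK)|_o=\ins([o])$ for $u$.

\begin{corollary}\label{cor:kill}
Let $\fd$ be a polynomial which is divisible by $p_1p_2$ in $R$. Suppose that $\fd^N$ divides $\alpha$ in $\Q[v,u,t,Q^{\pm1}]$ and that $N>\dim B$. Then for any sections $o_j$ the series $\langle\alpha_o\prod_j\ins([o_j])\rangle$ vanishes at $a_1=t$ and at $a_2=-t$.
\end{corollary}

\begin{proof}
Take $\gamma=s[o]+\sum_js_j[o_j]$ in Proposition~\ref{prop:EGL}. A product of $l$ sections has codimension $2l$ in $Y$. Hence the terms of the exponent that involve $s$ have the form $su+\sum_{l\geq1}\epsilon_ls^l$, where $\epsilon_l$ has coefficients in $\CH^{\geq l}(B)$. Moreover, $-c_1(\cK)|_o=v+\epsilon$ with $\epsilon\in\CH^1(B)$. Our series is therefore the coefficient of $\prod_js_j$ in a multiple of
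\begin{gather*}
\exp\Big(\epsilon\,\partial_v+\sum_l\epsilon_l\,\partial_u^l\Big)\alpha.
\end{gather*}
Only derivatives of $\alpha$ of order at most $\dim B$ occur, and these are divisible by $\fd$.
\end{proof}

\section{Localization on Quot schemes}

We return to $X/S$ and put $\chi=\chi(\cO_{X_s})$, $\iota=h^1(\cO_{X_s})$, and $c_0=|K\cdot H|$. Pull-back along a projective, generically finite surjection of smooth varieties is injective on Chow groups. We may therefore assume that $\pi$ has a section $o$ and that the classes in $P$ come from line bundles on $X$.

Fix a line bundle $\beta$ with class in $P$, and assume that $p_g=0$ or $\beta\cdot H>2c_0$. Let $\cQ_c$ be the projective $S$-scheme of rank two subsheaves $\cK\subset\cO^2$ on the fibers with $\det\cK\cong\cO(-\beta)$ and $c_2(\cK)=c$. We let $\C^\times$ act by identifying $\cO^2$ with $\cW$.

\begin{lemma}
The scheme $\cQ_c$ has an equivariant perfect obstruction theory over $S$ with virtual tangent bundle
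\begin{gather}\label{eq:tangent}
\chi(\cK,\cW)-\chi(\cK,\cK)+\chi(\cO,\cO)-\cO.
\end{gather}
\end{lemma}

\begin{proof}
Let $\mathcal G=\cO^2/\cK$. The scheme $\cQ_c$ is the truncation of a fiber of the determinant map from the derived Quot scheme to the derived Picard scheme, and the differential of this map is induced by the trace \cite{STV}. The tangent complex is thus the fiber of $R\Hom(\cK,\mathcal G)\to(\tau_{\geq1}R\Gamma(\cO))[1]$. We have to show that it has no cohomology in degree $2$. The group $\Ext^2(\cK,\mathcal G)=\Hom(\mathcal G,\cK(K))^\vee$ vanishes because $\mathcal G$ is torsion. The dual of $\Ext^1(\cK,\mathcal G)\to H^2(\cO)$ is the composition
\begin{gather*}
H^0(\cO(K))\to\Hom(\cK,\cK(K))\to\Ext^1(\mathcal G,\cK(K)).
\end{gather*}
A nonzero form in its kernel would map $\cO^2$ into $\cK(K)$. Taking determinants, $2K-\beta$ would be effective, contrary to our assumption.
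\end{proof}

To deal with irregular surfaces we need one more class. Let $\theta$ be a relatively ample line bundle on the Albanese scheme of $X/S$. Pull back $\mathrm{add}^*\theta-\operatorname{pr}_1^*\theta-\operatorname{pr}_2^*\theta$ to $X\times_SX$, and multiply by $H\boxtimes H$. By the hard Lefschetz theorem the resulting class $\Gamma$ is, on each fiber, a nondegenerate element of $H^3\otimes H^3$. Put
\begin{gather*}
\Xi=(\pi\times\pi)_*\big(\Gamma\cdot\ch_2(\cK)\boxtimes\ch_2(\cK)\big).
\end{gather*}
For $\alpha\in\Q[v,u,t,Q^{\pm1}]$ and a combination $\gamma$ of divisors with formal coefficients, let $I(\alpha,\gamma)$ be the component in $\CH^{p_g}(S)$ of the direct image of
\begin{gather*}
\sum_cQ^c\,\alpha_o\,\Xi^\iota\exp\ins(\gamma)\cap[\cQ_c]^\vir.
\end{gather*}
Since $\cQ_c$ is proper over $S$, \emph{no negative power of $t$ occurs in $I(\alpha,\gamma)$}. All our relations come from comparing this fact with the virtual localization formula \cite{GP}.

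The fixed points are the sheaves $I_{Z_1}(-D_1)e^{-t}\oplus I_{Z_2}(-D_2)e^t$, where the $D_i$ are effective divisors with $D_1+D_2\sim\beta$ and the $Z_i$ have lengths $n_i$ with $c=D_1D_2+n_1+n_2$. To state their contribution, note that on a single surface the integral of $\cF$ is a quadratic form in $D_1,D_2,K,\gamma$ plus a multiple of $c_2=12\chi-K^2$. We define
\begin{gather*}
\Psi(D_1,D_2)=Q^{D_1D_2}\,\frac{\delta^{\chi(D_1-D_2)}(-\delta)^{\chi(D_2-D_1)}}{p_1^{\chi(D_1)}p_2^{\chi(D_2)}}\,\exp\int\cF(a_1+D_1,a_2+D_2,K,c_2,0).
\end{gather*}
The terms that involve $\gamma$ give an additional factor
\begin{gather*}
\Psi_\gamma(D_1,D_2)=\exp\big(u_1\,\gamma D_1+u_2\,\gamma D_2+u_K\,\gamma K+u_\gamma\,\gamma^2\big),
\end{gather*}
where $u_K,u_\gamma\in QR$ are universal, symmetric, and of degrees $1$ and $2$. We abbreviate $\Res=\Res_{a_1=t}\Res_{a_2=-t}$.

We use the letter $x$ for a connected component of the scheme of Hodge classes in $\Lambda$, and also for the class that it parametrizes. The direct image of its virtual class is denoted by $Z(x)\in\CH^{p_g}(S)$.

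\begin{proposition}\label{prop:loc}
There are a constant $\kappa\neq0$ and an integer $N_0$, independent of $\beta$, with the following properties.

\textup{(i)} Suppose that $H^2(D_1)=H^2(\beta-D_1)=0$ for all line bundles $D_1$ lying over $x$. Then the fixed points over $x$ contribute to $I(\alpha,\gamma)$ the term
\begin{gather*}
\kappa\,Z(x)\Res\big(\alpha\,\omega^{2\iota}\,\Psi(x,\beta-x)\,\Psi_\gamma(x,\beta-x)\big).
\end{gather*}
This includes the case that there are no such fixed points.

\textup{(ii)} Suppose that $\beta H>2c_0$ and that $\fd^{N_0}$ divides $\alpha$, with $\fd$ as in Corollary~\ref{cor:kill}. Then the fixed points with $D_1H\leq c_0$ or $D_2H\leq c_0$ do not contribute to $I(\alpha,0)$.
\end{proposition}

\begin{proof}
We use that the virtual class of a quasi-projective scheme depends only on the class of the obstruction theory in $K$-theory \cite{Si}. Put $m_1=t$ and $m_2=-t$. The fixed part of \eqref{eq:tangent} is
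\begin{gather}\label{eq:fixed}
\big(\cO-\chi(\cO,\cO)\big)+T_{X^{[n_1]}\times X^{[n_2]}}+\sum_i\big(\chi(\cK_i,\cO e^{-m_i})-\cO\big).
\end{gather}

(i) Let $\Pi\subset\Pic(X/S)$ be the preimage of $x$, let $D_1$ be a Poincar\'e bundle, and put $D_2=\beta-D_1$. The first summand of \eqref{eq:fixed} is the virtual tangent bundle of $\Pi$. By the exponential sequence, $\Pi\to x$ is smooth and proper of relative dimension $\iota$, and $[\Pi]^\vir$ is the pull-back of $[x]^\vir$.

Our hypothesis implies that $R\mathcal{H}om_\pi(I_i(-D_i),\cO)$ is represented by a map of vector bundles $W_i^0\to W_i^1$ on $\Pi\times_SX^{[n_1]}\times_SX^{[n_2]}$. The fixed locus is the common zero scheme of the maps $\cO(-1)\to W_i^1$ in $\PP(W_1^0)\times\PP(W_2^0)$. This description, applied over the derived Picard scheme, gives an obstruction theory with class \eqref{eq:fixed}. On the fixed locus $a_i=m_i+h_i$, where $h_i$ is the hyperplane class. Pushing forward from the $i$-th zero scheme amounts to dividing by $\Eu(\chi(\cK_i,\cO e^{-m_i}))$ and taking the residue at $h_i=0$. Including the Euler class of the moving part of \eqref{eq:tangent}, we find that the contribution is the direct image of
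\begin{gather}\label{eq:contr}
\Res\Big(Q^{D_1D_2}\,\frac{\Eu(\chi(\cL_1,\cL_2)+\chi(\cL_2,\cL_1))}{\Eu(\chi(\cL,\cW))}\,\big\langle\alpha_o\,\Xi^\iota\exp\ins(\gamma)\big\rangle\Big)\cap[\Pi]^\vir.
\end{gather}
Its component of codimension $p_g$ is $Z(x)$ times the integral of the residue over a fiber $\Pi_0$ of $\Pi\to x$. This integral may be computed in cohomology.

Write $\Xi^\iota$ as the direct image from $X_s^{2\iota}$ of $\Gamma^{\boxtimes\iota}\prod_j\ins([o_j])$, where the $o_j$ are the tautological sections, and apply Proposition~\ref{prop:EGL} over $\Pi_0\times X_s^{2\iota}$. As $\Gamma$ lies in $H^3\otimes H^3$, only terms of degree $1$ on each factor $X_s$ survive. This excludes products of $[o_j]$ with another section or with $\gamma$. The remaining term on each factor is $\omega\varpi$, where $\varpi\in H^1(X_s)\otimes H^1(\Pi_0)$ is the K\"unneth component of $D_1$, and $-\varpi$ that of $D_2$. Both $\Gamma$ and $\varpi$ are nondegenerate. Hence $\Xi^\iota$ yields $\omega^{2\iota}$ times a class of top degree on $\Pi_0$, whose integral $\kappa$ is nonzero and independent of $x$ and $\beta$. In all other factors we may then discard the classes of positive degree on $\Pi_0$. The fraction in \eqref{eq:contr} becomes the one in the definition of $\Psi$, and $\alpha_o$ becomes $\alpha$ since $[o]^2=[o]\gamma=0$. This proves (i).

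(ii) By symmetry we may assume $D_1H\leq c_0$. Then $D_2H>c_0$ and $H^2(D_2)=0$. Let $\mathcal D$ be the scheme of effective divisors of degree at most $c_0$ in the fibers of $\pi$. It is projective over $S$, independent of $\beta$, and has a perfect obstruction theory with class $\chi(\cO,\cO(D_1))-\chi(\cO,\cO)$, see \cite{DKO}. We now take for $D_1$ the universal divisor, so that $a_1=t$. The fixed locus is the zero scheme attached to $\cK_2$ as in (i), formed over $\mathcal D\times_SX^{[n_1]}\times_SX^{[n_2]}$. The class \eqref{eq:fixed} differs from that of the obstruction theory so obtained by the additional obstruction bundle $\chi(\cL_1/\cK_1,\cO e^{-t})$, which is a summand of $\cV$. Hence the contribution has the form
\begin{gather*}
\Res_{a_2=-t}\big(A\cdot\langle\alpha_o\,\Xi^\iota\rangle|_{a_1=t}\big)\cap[\mathcal D]^\vir
\end{gather*}
with a class $A$ on $\mathcal D$. Write $[\mathcal D]^\vir$ as a combination of direct images of smooth varieties $B_0$ of dimension at most $\dim\mathcal D$. Corollary~\ref{cor:kill}, applied over $B_0\times_SX_S^{2\iota}$, shows that the contribution vanishes for $N_0=\dim\mathcal D+4\iota+1$.
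\end{proof}

\section{The universal series}\label{sec:univ}

Put $d_i=\chi(D_i)-\chi$ and $d=\chi(\beta)-\chi$, where $\beta=D_1+D_2$. Riemann--Roch gives
\begin{gather*}
D_i^2=2d_i+D_iK,\qquad D_1D_2=d-d_1-d_2,\qquad\chi(D_2-D_1)\equiv\chi(\beta)+D_1K\pmod2.
\end{gather*}
Therefore there are universal series $\zeta_1,\zeta_2,C_1,\dots,C_5$ such that
\begin{gather}\label{eq:mult}
\Psi(D_1,D_2)=(-1)^{\chi(\beta)+D_1K}\,\zeta_1^{-d_1}\zeta_2^{-d_2}\,C_1^{d}\,C_2^{\beta K}\,C_3^{K^2}\,C_4^{\chi}\,C_5^{(D_1-D_2)K}.
\end{gather}
Up to factors of degree $0$ in $1+QR$ they are
\begin{gather}\label{eq:lead}
\zeta_i\sim\frac{Qp_i}{\delta^4},\qquad C_1\sim\frac Q{\delta^2},\qquad C_2\sim\delta,\qquad C_4\sim\frac{\delta^2}{p_1p_2},\qquad C_3\sim C_5\sim1.
\end{gather}
Exchanging $a_1$ and $a_2$ exchanges the $\zeta_i$, changes the sign of $C_2$, inverts $C_5$, and fixes the other series. We determine the $C_j$ from the absence of poles in $t$ for three surfaces with $p_g=0$. For these, $S$ is a point and $Z(x)=1$.

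Let $F$ and $\Sigma$ be the two rulings of $\PP^1\times\PP^1$. For $g\in R$ and $b\geq0$ put
\begin{gather*}
I_b(g)=\sum_{\substack{b_1+b_2=b\\ b_i\geq0}}\Res\Big(g\,\Psi(b_1F,b_2F)\,e^{s(b_1u_1+b_2u_2-2u_K)}\Big)\in\Q[t^{\pm1}][[s,Q]].
\end{gather*}
If $g$ is polynomial, then $I_b(g)=I(g,s\Sigma)$ for $\beta=bF$, so that $I_b(g)$ has no pole in $t$. We need the converse.

\begin{lemma}\label{lem:test}
Let $g\in R$ be symmetric and homogeneous. If $I_b(g)\in\Q[t][[s,Q]]$ for all $b\geq0$, then $g$ is polynomial.
\end{lemma}

\begin{proof}
It suffices to show that $g_0=g|_{Q=0}$ has no pole along $\delta=0$. Indeed, we can then subtract a polynomial from $g$, divide by $Q$, and repeat. Once the degree is negative, all further coefficients must vanish.

At $Q=0$ we have
\begin{gather*}
I_b(g)=(-1)^{b+1}\sum_{b_1+b_2=b}\Res\Big(g_0\,\delta^2\prod_i\frac{e^{sb_ia_i}}{p_i^{b_i+1}}\Big).
\end{gather*}
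Let $W(a)=a^2-t^2-ye^{sa}$, and let $x_1,x_2\in\Q[t^{\pm1}][[s,y]]$ be its roots reducing to $t$ and $-t$ at $y=0$. Summing geometric series gives
\begin{gather*}
-\sum_b(-y)^bI_b(g)|_{Q=0}=\frac{g_0(x_1,x_2,t)\,(x_1-x_2)^2}{W'(x_1)W'(x_2)}.
\end{gather*}
By Weierstrass preparation, $W=U(a)(a^2-e_1a+e_2)$ with $e_i\in\Q[t][[s,y]]$ and $U\in1+y\Q[t,a][[s,y]]$. The right hand side is thus $-g_0(x_1,x_2,t)/U(x_1)U(x_2)$, and we conclude that $g_0(x_1,x_2,t)\in\Q[t][[s,y]]$.

Write $g_0(x_1,x_2,t)=G(e_1,e_2,t)/(e_1^2-4e_2)^l$ with a polynomial $G$ and $l$ minimal, and suppose $l>0$. Then $e_1^2-4e_2$ divides $G(e_1,e_2,t)$ in $\Q[[t,s,y]]$. Let $x=-st^2/2+\cdots\in\Q[[t,s]]$ solve $2x=s(x^2-t^2)$, and substitute $y=(x^2-t^2)e^{-sx}$. Then $W$ has the double root $x$, so $e_1=2x$, $e_2=x^2$, and $G(2x,x^2,t)=0$. But $x$ and $t$ are algebraically independent, since $s=2x/(x^2-t^2)$. Hence the polynomial $G$ is divisible by the discriminant, a contradiction.
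\end{proof}

From now on we put $q=\zeta_1\zeta_2$ and $\zeta=\zeta_2$, and we use the classical series
\begin{gather*}
\vartheta(\zeta)=\sum_{l\in\Z}(-1)^lq^{l(l-1)/2}\zeta^l=\prod_{n\geq1}(1-q^{n-1}\zeta)(1-q^n\zeta^{-1})(1-q^n),\\
\vartheta_0=\prod_{n\geq1}(1-q^n)^3,\qquad\Phi=\vartheta(\zeta)/\vartheta_0,\qquad\Delta=q\vartheta_0^8,\\
G_{2l}=-\frac{B_{2l}}{4l}+\sum_{n\geq1}\sigma_{2l-1}(n)q^n,\qquad\wp=-(\zeta\partial_\zeta)^2\log\vartheta(\zeta)-2G_2,\qquad\wp'=\zeta\partial_\zeta\wp,
\end{gather*}
where $\zeta\partial_\zeta$ is taken at fixed $q$. They lie in $\Q[[\zeta_1,\zeta_2]]\subset R$. Up to a power of $2\pi i$, the series $\wp$ is the Weierstrass function. The product expansion gives
\begin{gather}\label{eq:sigma}
\vartheta(e^{-z})=z\,\vartheta_0\exp\Big(-\frac z2-2\sum_{l\geq1}G_{2l}\frac{z^{2l}}{(2l)!}\Big).
\end{gather}

\begin{proposition}\label{prop:univ}
The series $\omega^2\wp$, $\omega^3\wp'$, $\omega^4G_4$, and $\omega^6G_6$ are polynomial. With $\xi=\beta-K$ we have
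\begin{gather}\label{eq:Psi}
\Psi(D_1,D_2)=(-1)^{\chi(\beta)+D_1K}\,Q^{d+2\chi}\,\omega^{K^2-\xi^2-6\chi}\,\Phi^{\xi^2}\vartheta_0^{K^2}\Delta^{-\chi}\,\zeta_1^{-d_1}\zeta_2^{-d_2}.
\end{gather}
\end{proposition}

\begin{proof}
Blow up $\PP^1\times\PP^1$ at a point, with exceptional curve $E$, and take $\beta=bF+jE$ and $\gamma=s\Sigma+s'E$. Since $F$ and $\Sigma$ are nef, the divisors at the fixed points have classes $D_i=b_iF+l_iE$ with $b_i\geq0$. All such classes have $H^2(D_i)=0$, so Proposition~\ref{prop:loc}(i) allows us to sum over all $l_i\in\Z$ with $l_1+l_2=j$. By \eqref{eq:mult} we obtain $I(1,\gamma)=I_b(g_j)$, where
\begin{gather*}
g_j=\frac{e^{-s'u_K-s'^2u_\gamma}}{(-C_1)^{j(j-1)/2}\,C_2^{j}\,C_3}\sum_{l_1+l_2=j}(-1)^{l_1}C_5^{l_2-l_1}\prod_i\zeta_i^{l_i(l_i-1)/2}e^{-s'l_iu_i}.
\end{gather*}
The coefficient of $s'^n$ in $g_j$ is symmetric and homogeneous of degree $n-j$. For $g_0$, $g_1$, and $Qg_2$ the coefficients lie in $R$, so they are polynomial by Lemma~\ref{lem:test}. In particular, they vanish in negative degree and are constant in degree $0$. For $j=1$ we have
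\begin{gather*}
g_1=(C_2C_3)^{-1}C_5\,e^{-s'(u_K+u_2)-s'^2u_\gamma}\,\vartheta(C_5^{-2}e^{-s'\omega}).
\end{gather*}
The constant term has degree $-1$ and therefore vanishes. This forces $C_5=1$. By \eqref{eq:sigma} the coefficient of $s'$ is then $\omega\vartheta_0/C_2C_3$. Further,
\begin{gather*}
g_0=C_3^{-1}e^{-s'u_K-s'^2u_\gamma}\,\vartheta(\zeta e^{-s'\omega}),\qquad g_2|_{s'=0}=-\frac{\zeta\,\vartheta(\zeta^{-1})}{C_1C_2^2C_3}=\frac{\vartheta(\zeta)}{C_1C_2^2C_3}.
\end{gather*}
The three terms of degree $0$ are congruent to $1$ modulo $Q$ by \eqref{eq:lead}, so they equal $1$. Thus
\begin{gather}\label{eq:C}
C_3=\vartheta(\zeta),\qquad C_2=\omega/\Phi,\qquad C_1=Q\Phi^2/\omega^2.
\end{gather}
Now $\log(g_1/s')$ and $\log g_0$ have polynomial coefficients. By \eqref{eq:sigma}, the first one shows that
\begin{gather*}
u_1+u_2+2u_K,\qquad u_\gamma+\omega^2G_2,\qquad\omega^4G_4,\qquad\omega^6G_6
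\end{gather*}
are polynomial. The coefficients of $s'^2$ and $s'^3$ in the second one show the same for $\omega^2\wp$ and $\omega^3\wp'$.

To find $C_4$ we use $C\times\PP^1$ for an elliptic curve $C$, with $F=\mathrm{pt}\times\PP^1$ and $\Sigma=C\times\mathrm{pt}$. Here $K=-2\Sigma$, $\chi=0$, and $\iota=1$. Take $\beta=(b+2)F$ and $\gamma=s\Sigma$. Then $D_i=d_iF$ with $d_i\geq0$. Terms with $d_i=0$ have no pole in $a_i$ and drop out. We compare the term $d_i=b_i+1$ with the term $(b_1,b_2)$ of $I_b$. By \eqref{eq:mult} and \eqref{eq:C}, the ratio of the integrands is
\begin{gather*}
-\kappa\,\frac{\omega^2C_1^2}{q\,C_2^4C_3^8C_4}\,e^{s(u_1+u_2+2u_K)}=-\kappa\,g\,e^{s(u_1+u_2+2u_K)},\qquad g=\frac{Q^2}{\omega^6\Delta\,C_4}\in1+QR.
\end{gather*}
The exponent is polynomial, so we can cancel the exponential by a choice of $\alpha$. Hence $I_b(g)$ has no pole in $t$, and Lemma~\ref{lem:test} gives $g=1$. Inserting these values in \eqref{eq:mult} and using $2d-\beta K+K^2=\xi^2$, we obtain \eqref{eq:Psi}.
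\end{proof}

It follows that $\fd=\omega^{12}\Delta$ is polynomial. It is divisible by $p_1p_2$ in $R$, as required in Corollary~\ref{cor:kill}. We write $\CT$ for the constant term of a Laurent series.

\begin{lemma}\label{lem:jac}
There is a polynomial $\alpha_J$ such that $J=\alpha_J\,\omega^{-8}\Delta^{-1}$ has the following property. For every $G\in\Q[[\zeta_1,\zeta_2]][q^{-1}]$, the coefficient of $Q^0t^{-1}$ in $\Res(JG)$ equals $\CT(G)$.
\end{lemma}

\begin{proof}
Define $J$, at fixed $Q$, by
\begin{gather*}
J\,da_1\wedge da_2\wedge dt=d\log\zeta_1\wedge d\log\zeta_2\wedge d\log\omega.
\end{gather*}
Put $w_1=(a_1-t)/t$, $w_2=(a_2+t)/t$, $w_3=Q/t^2$, and $\zeta_3=Q/\omega^2$. By \eqref{eq:lead}, the series $\zeta_1/\zeta_3$, $\zeta_2/\zeta_3$, $\zeta_3$ equal $w_1$, $w_2$, $w_3$ up to units of $\Q[[w_1,w_2,w_3]]$. Moreover,
\begin{gather*}
(a_1-t)(a_2+t)\,t\,J=\det(\partial\log\zeta_i/\partial\log w_j).
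\end{gather*}
The coefficient in question is the constant term in $w$ of $G$ times this determinant. It equals $\CT(G)$ by the invariance of formal residues under a change of coordinates.

It remains to find $\alpha_J$. Write $\doteq$ for equality up to a nonzero constant, and let $(Y_2,Y_3,Y_4,Y_6)=(\omega^2\wp,\omega^3\wp',\omega^4G_4,\omega^6G_6)$. Since $4G_4\,q\partial_qG_6-6G_6\,q\partial_qG_4\doteq\Delta$, we have
\begin{gather*}
dY_2\wedge dY_4\wedge dY_6\doteq\omega^{12}\wp'\Delta\;d\log\zeta\wedge d\log q\wedge d\log\omega.
\end{gather*}
By the Weierstrass equation, the left hand side is a nonzero constant multiple of $Y_3\,dY_2\wedge dY_3\wedge dY_4$. Hence
\begin{gather*}
\omega^9\Delta\,J\doteq\frac{\partial(Y_2,Y_3,Y_4)}{\partial(a_1,a_2,t)}=-\omega\,\frac{\partial(Y_2,Y_3,Y_4)}{\partial(v,u,t)},
\end{gather*}
and the last Jacobian is polynomial by Proposition~\ref{prop:univ}.
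\end{proof}

\section{Relations from weak Jacobi forms}

We now read $q$ and $\zeta$ as $e^{2\pi i\tau}$ and $e^{2\pi iz}$. By a \emph{model} we mean a unimodular lattice $\Lambda$ containing $V$ primitively, such that $P=V^\perp$ has exactly one positive square, together with a characteristic vector $K\in P$ of $\Lambda$. The family $X/S$ gives one model, and we shall need others. Let $\sigma$ be the signature of $\Lambda$, and let $\mu\colon P^\vee\to V^\vee/V$ be the gluing map. For $\xi\in2P$ with $\xi^2>0$ and a weak Jacobi form $\psi$ of index $\xi^2/2$ and weight $w$, define
\begin{gather*}
f_{\xi,\psi}=\eta^{3\sigma}\sum_{\nu\in P^\vee/\Z\xi}(-1)^{\nu K}\CT_\zeta\big(q^{-y^2/2}\zeta^{y\xi}\,\psi\big)\,\fe_{\mu(\nu)},\qquad y=\nu-K/2.
\end{gather*}
Let $\psi_n$, for $n$ modulo $\xi^2$, be the components of the theta decomposition of $\psi$, and let $y_0$ be the projection of $y$ to the negative definite space $\xi^\perp\subset P_\Q$. Then
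\begin{gather}\label{eq:theta}
\CT_\zeta\big(q^{-y^2/2}\zeta^{y\xi}\,\psi\big)=\psi_{-y\xi}\;q^{-y_0^2/2},
\end{gather}
so the sum is well defined. Another choice of $K$ changes $f_{\xi,\psi}$ at most by a sign. Recall from \cite[\S9]{EZ} that the weak Jacobi forms of index $m$ are the products of $\phi_{-2,1}^m=(\zeta^{-1}\Phi^2)^m$ with those homogeneous elements of $\C[\wp,\wp',G_4,G_6]$ whose pole at $z=0$ has order at most $2m$.

\begin{lemma}\label{lem:f}
\textup{(i)} The series $f_{\xi,\psi}$ is a weakly holomorphic modular form of type $\rho_V$ and weight $w'=w-1+(\rk P+3\sigma)/2$. The number $k+w'$ is an integer, and $\langle\Theta,f_{\xi,\psi}\rangle=0$ if it is odd.

\textup{(ii)} For any $c$ and any $\tau_0\in\H$, the values $f_{\xi,\psi}(\tau_0)$ with $\xi^2\geq c$ span $\C[V^\vee/V]$.
\end{lemma}

\begin{proof}
(i) Let $\Lambda_\ev$ and $P_\ev$ be the even sublattices. Summing \eqref{eq:theta} times $\fe_y$ over $y\in P_\ev^\vee/\Z\xi$ gives a weakly holomorphic form of type $\rho_{P_\ev^-}$ and weight $w-1+\rk P/2$. Indeed, this is the image of the product of $(\psi_{-n})_n$ and the theta series of $(\xi^\perp\cap P_\ev)^-$ under the intertwining map for the sublattice $\Z\xi\oplus(\xi^\perp\cap P_\ev)$ of $P_\ev$.

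Define $\varepsilon$ on $\Lambda_\ev^\vee/\Lambda_\ev$ by $\varepsilon(x-K/2)=(-1)^{xK}$ for $x\in\Lambda$, and by $0$ elsewhere. We claim that $\varepsilon$ is an eigenfunctional for $\rho_{\Lambda_\ev^-}$. For even $\Lambda$ this is trivial. For odd $\Lambda$, it is supported on the two classes outside $\Lambda$, where it has opposite signs. Since an odd vector of $\Lambda$ pairs integrally with $\Lambda$ and half-integrally with these classes, the Fourier transform of $\varepsilon$ is a multiple of $\varepsilon$. In both cases the translation $\tau\mapsto\tau+1$ acts by $e^{-2\pi i\sigma/8}$, because characteristic vectors have square $\sigma$ modulo $8$. A character of $\Mp_2(\Z)$ is determined by its value on this translation, so $\varepsilon$ has the character of $\eta^{-3\sigma}$. Pulling $\varepsilon$ back to $V\oplus P_\ev$ and contracting with the above form gives $\eta^{-3\sigma}f_{\xi,\psi}$. This proves the first assertion.

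The positive index of $\Lambda$ is odd, so $k+w'=w-1+(\rk\Lambda+3\sigma)/2\equiv w+K^2\pmod2$. The substitution $\nu\mapsto K-\nu$ shows that the components of $f_{\xi,\psi}$ at $\mu$ and $-\mu$ differ by the factor $(-1)^{w+K^2}$. Those of $\Theta$ agree.

(ii) With $m=\xi^2/2$, the forms $\phi_{-2,1}^m\wp^i$ for $0\leq i\leq m$ and $\phi_{-2,1}^m\wp^i\wp'$ for $0\leq i\leq m-2$ restrict at $\tau_0$ to a basis of the theta functions of index $m$. So the vectors $(\psi_n(\tau_0))_n$ span $\C^{2m}$. Given $\nu$ with $y^2>0$, take for $\xi$ a large multiple of $y$. By \eqref{eq:theta}, the span in question contains
\begin{gather*}
\sum_{\lambda\in P^\vee\cap y^\perp}(-1)^{\lambda K}e^{-\pi i\lambda^2\tau_0}\,\fe_{\mu(\nu+\lambda)}.
\end{gather*}
Let $\nu$ tend to infinity in a fixed coset of $P$, in such a way that the direction of $y$ converges to a positive vector which is orthogonal to no nonzero element of $P^\vee$. By dominated convergence the sum tends to $\fe_{\mu(\nu)}$.
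\end{proof}

For constants $N$ and $c$ we consider the following property of a model:
\begin{gather}\label{eq:rel}
\CT\langle\Theta,\Delta^Nf_{\xi,\psi}\rangle=0\quad\text{whenever $\xi^2\geq c$ and $\Delta^Nf_{\xi,\psi}$ has weight $2-k$.}
\end{gather}

\begin{proposition}\label{prop:rel}
The model given by $X/S$ satisfies \eqref{eq:rel} for suitable $N$ and $c$.
\end{proposition}

\begin{proof}
Replacing $(\xi,z)$ by $(-\xi,-z)$ if necessary, we may assume $\xi H>0$. As $(\xi H)^2\geq\xi^2H^2$, a large $c$ ensures that $\beta=\xi+K$ satisfies $\beta H>2c_0$. By linearity we may assume that $\psi$ has rational coefficients. Write $\psi=\phi_{-2,1}^{\xi^2/2}\varphi$. The weight condition in \eqref{eq:rel} says that $\Delta^{N-1}\varphi$ has weight
\begin{gather*}
w_1=\xi^2-9-(\rk\Lambda+3\sigma)/2=\xi^2-K^2+6\chi-8-2\iota.
\end{gather*}
Here we used $\sigma=K^2-8\chi$ and $12\chi-K^2=2-4\iota+\rk\Lambda$. By Proposition~\ref{prop:univ},
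\begin{gather*}
\alpha=\alpha_J\,Q^{-d-2\chi}\,\omega^{w_1}\Delta^{N-1}\varphi
\end{gather*}
lies in $\Q[v,u,t,Q^{\pm1}]$ and is divisible by $\fd^{N-1}$. We take $N>N_0$. In the product $\alpha\,\omega^{2\iota}\Psi$ the powers of $Q$ and $\omega$ cancel, and \eqref{eq:Psi} gives
\begin{gather*}
\alpha\,\omega^{2\iota}\,\Psi(x,\beta-x)=(-1)^{\chi(\beta)+xK}\,J\,G_x,\\
G_x=\zeta_1^{-d_1}\zeta_2^{-d_2}\,\Phi^{\xi^2}\varphi\,\vartheta_0^{K^2}\Delta^{N-\chi}=q^{-y^2/2}\zeta^{y\xi}\,\eta^{3\sigma}\Delta^N\psi.
\end{gather*}
In the last equation $y=x-K/2$, so that $d_1=y^2/2-K^2/8$ and $d_1-d_2=y\xi-\xi^2/2$.

The coefficient of $Q^0t^{-1}$ in $I(\alpha,0)$ vanishes. If $c_0<xH<\beta H-c_0$, then Proposition~\ref{prop:loc}(i) applies to $x$, and all other fixed points are covered by Proposition~\ref{prop:loc}(ii). Lemma~\ref{lem:jac} therefore yields
\begin{gather}\label{eq:strip}
\sum_{c_0<xH<\beta H-c_0}(-1)^{xK}\,Z(x)\CT(G_x)=0.
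\end{gather}
If $|xH|\leq c_0$, then the Hodge index theorem bounds $d_1$ from above, independently of $\xi$. The same holds for $d_2$ if $|(\beta-x)H|\leq c_0$. The first formula for $G_x$ shows that $\CT(G_x)=0$ unless $d_1,d_2\geq N-\chi$. So, after enlarging $N$ independently of $\xi$, we may replace the range of summation in \eqref{eq:strip} by $0\leq yH<\xi H$. This is a fundamental domain for translation by $\xi$. Now write $x=\lambda+\nu$ with $\nu\in P^\vee$ and $\lambda\in\mu(\nu)+V$. The classes $Z(x)$ with given $\nu$ and $-\lambda^2/2=m$ add up to $Z(m,\mu(\nu))$. Thus \eqref{eq:strip} becomes \eqref{eq:rel}.
\end{proof}

It remains to remove the factor $\Delta^N$. For this we use a variant of Borcherds' embedding trick \cite[\S8]{Bo1}.

\begin{corollary}\label{cor:final}
There are a model and a constant $c$ with the following property. For every linear form $\ell$ on $\CH^{p_g}(S)$ and every $f=f_{\xi,\psi}$ with $\xi^2\geq c$, of weight $w'$ say, the series $\langle\ell(\Theta),f\rangle$ is a weakly holomorphic modular form of weight $k+w'$. The values of these $f$ at any point of $\H$ span $\C[V^\vee/V]$.
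\end{corollary}

\begin{proof}
We first show that \eqref{eq:rel} persists, with the same $N$ and $c$, when we replace $P$ by $P\oplus\Z E$ with $E^2=-1$, and $K$ by $K+E$. Let $\xi'=\xi+2aE$ with $\xi'^2\geq c$. Then $\xi^2\geq c$. Summing over the coefficient of $E$ in the definition of $f_{\xi',\psi}$ gives
\begin{gather*}
f_{\xi',\psi}=f_{\xi,\psi\psi_a},\qquad\psi_a=\eta^{-3}\sum_{l\in\Z+\frac12}(-1)^{l+\frac12}q^{l^2/2}\zeta^{-2al}.
\end{gather*}
Up to sign, $\psi_a$ is the weak Jacobi form $\phi_{-1,2}(\tau,az)$ of weight $-1$ and index $2a^2$. This proves the claim.

Starting from Proposition~\ref{prop:rel}, we adjoin $H^2$ such vectors $E_i$. Then $H+\sum_{i<H^2}E_i$ has square $1$ and is orthogonal to the last of the $E_i$. So we obtain a model satisfying \eqref{eq:rel} in which $P$ has an orthogonal summand $\langle1\rangle\oplus\langle-1\rangle$. This is the model in the statement.

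Let $W$ be a positive definite even unimodular lattice of rank $n$, where $24\mid n$. By the classification of odd indefinite unimodular lattices, there is an isometry $P\oplus\langle-1\rangle^n\cong P\oplus W^-$ which is the identity on the complement in $P$ of that summand. In particular, it respects the gluing maps. Hence \eqref{eq:rel} holds for $P\oplus W^-$, still with the same $N$ and $c$. We apply it to $\xi\in2P$ and $g\psi$, where $g$ is a holomorphic modular form for $\operatorname{SL}_2(\Z)$. This gives
\begin{gather*}
\CT\big(h\,\langle\Theta,f\rangle\big)=0,\qquad h=\Delta^{N-n/8}\,\theta_W\,g,
\end{gather*}
whenever $h$ has weight $2-k-w'$. By Lemma~\ref{lem:f} we may assume that this weight is even. The theta series of orthogonal sums of $E_8$ and Leech lattices span the modular forms of weight $n/2$. Since $12\mid n/2$, the products $\theta_Wg$ span all modular forms of their weight, provided that $n$ is large. So the forms $h$ span all weakly holomorphic forms of weight $2-k-w'$ with a pole of order at most $n/8-N$. Letting $n\to\infty$, we see that $\langle\ell(\Theta),f\rangle$ pairs to zero with every weakly holomorphic form of that weight. By Serre duality \cite[\S3]{Bo2} it is a weakly holomorphic form of weight $k+w'$. The last assertion is Lemma~\ref{lem:f}(ii).
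\end{proof}

\end{document}
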